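\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}\newcommand{\F}{\mathcal F}\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}\newcommand{\VV}{\mathcal V}\newcommand{\LL}{\mathcal L}
\newcommand{\ft}{\mathfrak t}\newcommand{\fa}{\mathfrak a}\newcommand{\fM}{\mathfrak M}
\newcommand{\Sk}{\operatorname{Sk}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{The Homflypt polynomial extends to every oriented $3$-manifold}
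\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the empty link is nonzero in the Homflypt skein module of every oriented $3$-manifold $M$, taken over the field of rational functions. Equivalently, the Homflypt polynomial extends from links in a ball to all links in $M$. For closed $M$ we prove that this module is infinite dimensional unless $M$ is a connected sum of copies of $S^1\times S^2$, where Gilmer and Zhong found it to have dimension one. We also prove that the empty link is nonzero in the generic $SL_N$ skein module of $M$ for every $N$. The proofs attach a formal Gaussian to each piece of the geometric decomposition of $M$.

\medskip
\noindent{\bf AMS Classification}\quad 57K31, 57K14, 57K32

\noindent{\bf Keywords}\quad Skein module, empty link, JSJ decomposition, quantum torus
\end{abstract}

\maketitle

\section{Introduction}

Links in this paper are oriented and framed unless we say otherwise, and the empty link $\emptyset$ is allowed. Put $\Lambda=\Z[x^{\pm1},v^{\pm1},s^{\pm1},(s-s^{-1})^{-1}]$ and $\F=\Q(x,v,s)$.

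\begin{Def}
{\bf The Homflypt skein module.} For an oriented $3$-manifold $M$ and a commutative $\Lambda$-algebra $\mathcal R$, the $\mathcal R$-module $S_{\mathcal R}(M)$ has one generator for each isotopy class of links in $M$, and the relations
$$x^{-1}L_+-xL_-=(s-s^{-1})L_0,\qquad L^{+}=xv^{-1}L,\qquad L\sqcup O=\frac{v^{-1}-v}{s-s^{-1}}\,L .$$
Here $L_+,L_-,L_0$ is a skein triple, $L^+$ is $L$ with one extra positive twist, and $O$ is a trivial component.
\end{Def}

A link in a ball equals its Homflypt polynomial times $\emptyset$. So the polynomial extends to an $\F$-valued invariant of all links in $M$, obeying the same relations, exactly when $\emptyset\ne0$ in $S_\F(M)$. Gilmer and Zhong \cite{GZ2} proved that $S_\F(M_1\#M_2)\cong S_\F(M_1)\otimes S_\F(M_2)$. With \cite{GZ1}, this showed that $\emptyset$ is a basis of $S_\F(\#^mS^1\times S^2)$, and gave a Homflypt rational function for links in these manifolds. We show that such a function exists for every $3$-manifold, and that their examples are the only closed ones for which it is unique.

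\begin{Thm}\label{T1}
For every oriented $3$-manifold $M$, the empty link is nonzero in $S_\F(M)$.
\end{Thm}

For a knot $\gamma$, let $\gamma^{(k)}$ be the link made of $2k$ parallel copies of $\gamma$, of which $k$ have their orientation reversed.

\begin{Thm}\label{T2}
Let $M$ be a closed connected oriented $3$-manifold which is not $\#^mS^1\times S^2$ for any $m\ge0$. There is a knot $\gamma\subset M$ for which the links $\gamma^{(k)}$, $k\geq0$, are linearly independent in $S_\F(M)$.
\end{Thm}

\begin{remark}
Kalfagianni and Lin \cite{KL} constructed power series extensions of the Homflypt polynomial for a class of rational homology spheres, and Cornwell \cite{Co} constructed a polynomial extension for lens spaces. Kaiser \cite[Theorem 1.2]{Ka} proved a linear independence theorem for manifolds without essential singular spheres or tori. It implies Theorem~\ref{T1} and infinite dimensionality for closed hyperbolic manifolds and for spherical manifolds other than $S^3$. Essential tori are the obstruction in the methods of \cite{KL,Ka}, and they are the main subject of this paper.
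\end{remark}

A null-homologous link $L$ has a self-linking number $w(L)\in\Z$. The elements $(v/x)^{w(L)}L$ do not depend on the framing, and they satisfy the relations above with $x=v$. Thus the summand of $S_\F(M)$ spanned by null-homologous links comes from the unframed skein module by extending scalars. Since $\gamma^{(k)}$ is null-homologous, both theorems hold for unframed links.

\begin{Cor}
Every oriented $3$-manifold $M$ has a $\Q(v,s)$-valued isotopy invariant $\phi$ of unframed oriented links which satisfies $v^{-1}\phi(L_+)-v\phi(L_-)=(s-s^{-1})\phi(L_0)$ and equals the Homflypt polynomial on links in a ball. If $M$ is closed and connected, $\phi$ is unique if and only if $M$ is $\#^mS^1\times S^2$ for some $m\geq 0$. Otherwise these invariants form an infinite dimensional affine space.
\end{Cor}

\begin{Def}
{\bf The $SL_N$ skein module.} Let $\K=\C((h^{1/2}))$, $s=e^{h/2}$ and $N\ge2$. We write $\Sk_N(M)$ for the $\K$-vector space spanned by ribbon graphs in $M$, colored by finite dimensional type $1$ modules over $U_s(\mathfrak{sl}_N)$, modulo the relations which hold in balls \cite{GJS}. Coloring a link by the vector representation $V$ defines a map $S_\K(M)\to\Sk_N(M)$, where
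\begin{equation}\label{spec}
x=s^{-1/N},\qquad v=s^{-N}.
\end{equation}
\end{Def}

We deduce Theorem~\ref{T1} from the following result.

\begin{Thm}\label{T3}
For every oriented $3$-manifold $M$ and every $N\ge2$, the empty link is nonzero in $\Sk_N(M)$.
\end{Thm}

For $N=2$ this concerns the Kauffman bracket skein module over $\Q(A)$, up to extension of scalars and signs which are absorbed by a spin structure \cite{Ba}.

\begin{Cor}
The Kauffman bracket extends to a $\Q(A)$-valued skein invariant of links in every oriented $3$-manifold.
\end{Cor}

\begin{remark}
Detcherry, Kalfagianni and Sikora \cite{DKS} proved this corollary for rational homology spheres, using the nonvanishing of their quantum invariants. We make no use of roots of unity as values of $s$.
\end{remark}

We rely on geometrization, on the work of Gunningham, Jordan and Vazirani on skeins in a thickened torus, and on a rigidity theorem of Menal-Ferrer and Porti. We map the skein module of each geometric piece to a module over a Weyl algebra, sending $\emptyset$ to a Gaussian. The Gaussian records the cusp shapes of a hyperbolic piece, or the fiber slopes of a Seifert piece. These data always differ on the two sides of a JSJ torus, so the Gaussians have a nonzero pairing.

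Section 2 treats gluing along tori. Sections 3 and 4 treat hyperbolic and Seifert pieces. Theorems~\ref{T1} and \ref{T3} are proved in section 5, and section 6 contains an example. Sections 7 and 8 supply three lemmas used earlier. Theorem~\ref{T2} is proved in section 9.

\section{Gluing along tori}

\subsection{The skein algebra of a torus}

Let $G=SL_N(\C)$, with Weyl group $W$ and longest element $w_0$. The weight lattice $P$ is spanned by $\varepsilon_1,\dots,\varepsilon_N$, where $\sum\varepsilon_i=0$, $(\varepsilon_i,\varepsilon_i)=1-1/N$, and $(\varepsilon_i,\varepsilon_j)=-1/N$ for $i\ne j$. For $u\in\ft=P\otimes\C$, put $u_i=(\varepsilon_i,u)$ and $u_{ij}=u_i-u_j$. Let $\delta$ be half the sum of the positive roots. The twist acts on the simple module $V_\lambda$ by $s^{(\lambda,\lambda+2\delta)}$. Put $q=s^2$. We write $z^\nu$ for the basis of $\K[P]$, and $\Delta=\sum_w\sgn(w)z^{w\delta}$.

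We use the following standard facts \cite{Si,GJS}. The map $S_\K(M)\to\Sk_N(M)$ is onto. The functor $\Sk_N$ takes disjoint unions and connected sums to tensor products. We have $\Sk_N(D^2\times S^1)=\K[P]^W$, and the closure of an endomorphism $\psi$ of a module $X$ is $\tr_X(\psi z)$, where $z$ acts on vectors of weight $\nu$ by $z^\nu$. We have $\Sk_N(S^2\times S^1)=\K\emptyset$, and there the closure of $\psi$ is its trace on $\Hom(X,\mathbf 1)$.

Let $T$ be an oriented torus. On $\Gamma_T=H_1(T)\otimes P$ define $\omega(a\otimes\beta,b\otimes\beta')=(a\cdot b)(\beta,\beta')$. The quantum torus $A_T$ has a $\K$-basis $e_g$, $g\in\Gamma_T$, with $e_ge_{g'}=s^{\omega(g,g')}e_{g+g'}$. Reversing the orientation of $T$ gives the opposite algebra. Put $p_a=\sum_ie_{a\otimes\varepsilon_i}$. Then
\begin{equation}\label{comm}
x^{-d}p_bp_a-x^dp_ap_b=(s^d-s^{-d})p_{a+b},\qquad d=b\cdot a .
\end{equation}
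When a basis with $b\cdot a=1$ has been chosen, we write $z^\beta=e_{a\otimes\beta}$ and $\tau^\beta=e_{b\otimes\beta}$. Then $A_T$ acts on $\K[P]$, with $\tau^\beta\cdot z^\nu=q^{(\beta,\nu)}z^\nu$.

\begin{Thm}[Gunningham, Jordan, Vazirani]\label{GJV}
{\rm(a)} The algebra $\Sk_N(T\times I)$ is isomorphic to $A_T^W$.

{\rm(b)} In the skein category of $T$, every object with trivial central character is a retract of a finite direct sum of copies of the empty object.
\end{Thm}

Part (a) is from \cite{GJV1}, see also \cite[section 1.5]{GJV2}. Part (b) is contained in \cite[Theorem 1.5]{GJV2}. We need the following normalization.

\begin{Lem}\label{norm}
The isomorphism in {\rm(a)} can be chosen to send each essential simple closed curve $a$ to $p_a$. For a solid torus with longitude $a$ and meridian $b$, multiplication by $\Delta$ is then an $A_T^W$-linear map $\Sk_N(D^2\times S^1)\to\K[P]$.
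\end{Lem}

\begin{proof}
On $\Delta\K[P]^W$, the curves $\pm a$ act as $p_{\pm a}$. The curves $\pm b$ act on the core colored by $V_\lambda$ by $\sum_iq^{\pm(\varepsilon_i,\lambda+\delta)}$, and so they act as $p_{\pm b}$. For $d=1$, equation \eqref{comm} is the skein relation. By the Euclidean algorithm, every essential simple closed curve $c$ acts as $p_c$.

These curves generate the skein algebra \cite{MS}. By \eqref{comm}, the corresponding $p_c$ generate all the power sums $p_c$, $c\in H_1(T)$. These generate $A_T^W$, by induction on the number of indices $i$ occurring in a monomial. Finally $A_T$ is simple and $W$ acts by outer automorphisms, so $A_T^W$ is simple \cite[chapter 2]{Mo}. By (a), both algebras act faithfully on $\Delta\K[P]^W$, and we have seen that their images agree.
\end{proof}

\subsection{States}

Let $Y$ be a compact oriented $3$-manifold whose boundary consists of tori. Let $A_{\partial Y}$ be the tensor product of their quantum tori.

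\begin{Def}
{\bf States.} A \emph{state} on $Y$ is a linear map $\Phi$ from $\Sk_N(Y)$ to an $A_{\partial Y}$-module, such that $\Phi(a\cdot y)=p_a\Phi(y)$ for every essential simple closed curve $a\subset\partial Y$.
\end{Def}

Lemma~\ref{norm} gives a state on the solid torus with $\emptyset\mapsto\Delta\in\K[P]$. It also gives a state on $T\times I$ with $\emptyset\mapsto1\in A_T$.

\begin{Lem}[The Gluing Lemma]\label{glue}
Let $Y'$ be obtained from $Y$, which may be disconnected, by identifying two boundary tori. Let $\Phi$ be a state on $Y$ with values in $E$. Let $E'$ be the quotient of $E$ by the images of all $e_g-e_{g'}$, where $g$ and $g'$ correspond under the identification. Then $Y'$ has a state with values in $E'$ which agrees with $\Phi$ on skeins in $Y$.
\end{Lem}

\begin{proof}
By Walker's gluing theorem \cite[Theorem 2.5]{GJS}, $\Sk_N(Y')$ is the coend of the relative skein modules of $Y$ over the skein category of the torus. It splits according to the central character of the object on the torus. By Theorem~\ref{GJV}(b), the summand with trivial character may be computed using the empty object alone. So it is the quotient of $\Sk_N(Y)$ which identifies the two actions of the skein algebra of the torus. The map $\Phi$ descends to this quotient. Extend it by zero on the other summands.
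\end{proof}

\subsection{Gaussian states}

Fix a spin structure on the manifold under discussion. For an essential simple closed curve $a$ on an embedded torus $T$, the tangent to $a$ and the normal to $T$ determine a loop in the frame bundle. Put $\kappa(a)=1$ if this loop lifts to a closed loop in the spin bundle, and $\kappa(a)=-1$ otherwise. This is a homomorphism $H_1(T)\to\{\pm1\}$, equal to $-1$ on the meridian of a solid torus. In a Seifert manifold all regular fibers have the same sign, and this sign is $-1$ if there is an exceptional fiber of even order. Define a character of $\Gamma_T$ by
$$\zeta(a\otimes\beta)=\kappa(a)^{2(\beta,\delta)} .$$
It is trivial for odd $N$.

Let $\WW_T$ be the complex Weyl algebra with generators $\hat g$, depending linearly on $g\in\Gamma_T\otimes\C$, and relations $[\hat g,\hat g']=\omega(g,g')$. Choose a Lagrangian subspace $\ell_T\subset\Gamma_T\otimes\C$ for each torus in $\partial Y$. Put $\ell=\bigoplus\ell_T$, $\WW=\bigotimes\WW_T$ and
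$$\VV_\ell=(\WW/\WW\hat\ell)((h^{1/2})).$$
This is an $A_{\partial Y}$-module, with $e_g$ acting as $\zeta(g)\exp(h^{1/2}\hat g)$. Let $1_\ell$ be the class of $1$. A state with values in $\VV_\ell$ is called \emph{Gaussian of type $\ell$}.

\begin{Lem}\label{pair}
Cut a closed manifold $M$ along tori into pieces $Y_i$ with Gaussian states $\Phi_i$. Suppose that the two Lagrangians at each cutting torus are transverse. Then there is a linear map $\phi:\Sk_N(M)\to\K$ with the following properties, for $y_i\in\Sk_N(Y_i)$. If $\Phi_i(y_i)=c_i1_{\ell_i}+O(h^{1/2})$ for all $i$, with $c_i\in\C$, then $\phi(\bigsqcup y_i)=\prod c_i+O(h^{1/2})$. If some $\Phi_i(y_i)$ is zero, then $\phi(\bigsqcup y_i)=0$.
\end{Lem}

\begin{proof}
If $\ell_T$ and $\ell'_T$ are transverse, normal ordering shows that $\WW_T/(\hat\ell'_T\WW_T+\WW_T\hat\ell_T)$ is one dimensional and spanned by $1$. Contract in this way at every torus, one power of $h^{1/2}$ at a time, and apply Lemma~\ref{glue}.
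\end{proof}

\section{States for hyperbolic pieces}

\subsection{Deforming a character}

Let $R=\C[[h]]$. Let $\Sk^R(Y)$ be the skein module defined by the $U_h(\mathfrak{sl}_N)$-modules which are free of finite rank over $R$. Then $\Sk^R(Y)\otimes_R\K=\Sk_N(Y)$. For a link $L$ and a representation $\rho$, let $\tr_\rho L$ be the product of the traces of $\rho$ on the components of $L$.

Let $Y$ be connected, with boundary tori $T_1,\dots,T_n$, where $n\ge0$. Choose an essential simple closed curve $a_c$ on each $T_c$. The letter $\sigma$ will range over the curves $a_c$ colored by the fundamental modules, and over the corresponding trace functions. A matrix is called regular if its minimal polynomial has degree $N$. The next lemma is proved in section 7.

\begin{Lem}[The Deformation Lemma]\label{deform}
Let $\rho:\pi_1Y\to G$ be completely reducible. Suppose that each $\rho(a_c)$ is regular and that $H^1(Y;\Ad\rho)\to H^1(\partial Y;\Ad\rho)$ is injective. Then the scheme $\Hom(\pi_1Y,G)$ is smooth at $\rho$. Moreover $\Sk^R(Y)$ has a decreasing filtration by submodules of finite codimension over $\C$, with completion $\hat S$, such that:

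{\rm(a)} the algebras $\Sk^R(T_c\times I)$ preserve the filtration, while $h$ and the elements $\sigma-\sigma(\rho)$ raise it;

{\rm(b)} $\hat S$ has no $h$-torsion;

{\rm(c)} sending links to their trace functions identifies $\hat S/h\hat S$ with the completed local ring of the character variety at $\rho$.
\end{Lem}

If $n=0$, the hypothesis says that $H^1(Y;\Ad\rho)=0$. The orbit of $\rho$ is then open and the local ring is $\C$. So $\hat S=R\emptyset$, and we obtain:

\begin{Prop}\label{rigid}
Let $M$ be closed, and let $\rho:\pi_1M\to G$ be completely reducible with $H^1(M;\Ad\rho)=0$. There is a linear map $\phi:\Sk_N(M)\to\K$ with $\phi(L)=\tr_\rho L+O(h)$ for every link $L$.
\end{Prop}

\subsection{The state of a cusped manifold}

Suppose that the interior of $Y$ is complete hyperbolic of finite volume. Its frame bundle is $\pi_1Y\backslash PSL_2(\C)$, so the spin structure amounts to a lift of the holonomy to $SL_2(\C)$. Let $\rho$ be the $(N-1)$st symmetric power of this lift. It is irreducible.

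On a boundary torus $T$, let $\theta:H_1(T;\C)\to\C$ be the linear extension of the translation part of the holonomy. A straight curve on a horospherical torus, with its frame, is an orbit of a unipotent one-parameter group. Hence
$$\rho(a)=\kappa(a)^{N-1}\exp(\theta(a)\mathfrak n),\qquad a\in H_1(T),$$
for a regular nilpotent matrix $\mathfrak n$. Put $\ell_T=(\ker\theta)\otimes\ft$.

\begin{Thm}[Menal-Ferrer, Porti \cite{MP1,MP2}]\label{MP}
The map $H^1(Y;\Ad\rho)\to H^1(\partial Y;\Ad\rho)$ is injective. For any choice of the curves $a_c$, the functions $\sigma$ are local coordinates on the character variety at $\rho$.
\end{Thm}

For closed $Y$ this is Raghunathan's vanishing theorem. Now assume $n\geq1$.

\begin{Prop}\label{hyp}
There is a Gaussian state $\Phi$ on $Y$, of type $\ell=\bigoplus\ell_T$, with $\Phi(L)=(\tr_\rho L)1_\ell+O(h^{1/2})$ for every link $L\subset Y$.
\end{Prop}

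\begin{proof}
Choose bases with $b_c\cdot a_c=1$ and $\kappa(a_c)=1$. Put $\theta_c=\theta(b_c)/\theta(a_c)$. Let $u=(u^1,\dots,u^n)$ be a formal variable in $\ft^n$, and let $\PP=\C[[u,h]]$. In this proof $W$ and $P$ denote the products of $n$ copies, one for each cusp, and $A=A_{\partial Y}$. We regard $z^\beta$ as the element $e^{(\beta,u)}$ of $\PP$. Let $D^\beta$ be the automorphism $u\mapsto u+h\beta$ of $\PP$.

The ring $\PP^W$ is the power series ring in $h$ and the $\sigma-\sigma(\rho)$. By Lemma~\ref{deform} and Theorem~\ref{MP}, the map $F\mapsto F\emptyset$ is a topological isomorphism $\PP^W\to\hat S$. Write $[y]$ for the element of $\PP^W\otimes_R\K$ which corresponds to a skein $y$. The algebra $A^W$ acts on this space by $\K$-linear combinations of continuous operators on $\PP^W$.

\medskip
{\bf Step 1. The action is by difference operators.} Let $\K(z)$ and $\mathcal Q$ be the fraction fields of $\K[P]$ and $\PP\otimes_R\K$. Put $A'=\bigoplus_\beta\K(z)\tau^\beta$. By Galois descent, $A'=\K(z)\otimes_{\K[P]^W}A^W$. So the map $\alpha\mapsto\alpha\cdot1$ on $A^W$ extends to a $W$-equivariant $\K(z)$-linear map $A'\to\mathcal Q$. Let $r_\beta$ be the image of $\tau^\beta$, and define
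$$\Theta\Big(\sum C_\beta\tau^\beta\Big)=\sum C_\beta r_\beta D^\beta .$$
For $\alpha\in A^W$ and $F\in\K[P]^W$ we have $\alpha\cdot F=(\alpha F)\cdot1=\Theta(\alpha)F$. After clearing denominators, continuity gives $\alpha\cdot F=\Theta(\alpha)F$ for all $F\in\PP^W$.

The restrictions of the $D^\beta$ to $\PP^W$ are distinct ring homomorphisms, so they are linearly independent over $\mathcal Q$. Therefore $\Theta$ is multiplicative on $A^W$. It is $\K(z)$-linear on both sides, so it is multiplicative on $A'$. Thus
\begin{equation}\label{cocycle}
r_0=1,\qquad r_{\beta+\beta'}=r_\beta\,D^\beta r_{\beta'},\qquad r_{w\beta}=w(r_\beta).
\end{equation}

{\bf Step 2. The poles of $r_\beta$.} Fix a cusp $c$, and write $a$, $b$, $u_i$, $z_i=e^{u_i}$ and $r_i=r_{\varepsilon_i}$ for the objects attached to it. Choose a holomorphic family of representations near $\rho$, parametrized by the $\sigma$. In this family the matrix of $a$ is regular. So the logarithm of the matrix of $b$, multiplied first by the sign $\kappa(b)^{N-1}$, is a polynomial of degree less than $N$ in the logarithm of the matrix of $a$. Its coefficients are $W$-invariant series in $u$, and so have no linear terms. Hence the trace of $a^kb$ is $\sum_iz_i^kr_i^0$, where
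\begin{equation}\label{lead}
r_i^0=\kappa(b)^{N-1}\exp\big(\theta_cu_i+O(u^2)\big)\in\C[[u]].
\end{equation}
Applying the simple closed curve $b+ka$ to $\emptyset$ shows that $\sum_iz_i^kr_i$ lies in $\PP$ and reduces modulo $h$ to this trace. Solving the Vandermonde system, we find that $r_i\prod_{j\ne i}u_{ij}$ lies in $\PP$ and reduces to $r_i^0\prod_{j\ne i}u_{ij}$.

Localize $\PP$ at the prime $(h,u_{12})$. This gives a regular local ring, preserved by every $D^\beta$. In it $r_3,\dots,r_N$ are units, and $u_{12}r_1$ is a prime element. By \eqref{cocycle} and $\sum\varepsilon_i=0$, the element $r_1D^{\varepsilon_1}r_2$ is also a unit. So $u_{12}r_1$ divides $u_{12}(u_{12}+h)$, and is an associate of $u_{12}$ or of $u_{12}+h$. By symmetry the same alternative holds for all pairs $i,j$ at this cusp. In the first case each $r_i$ is a unit of $\PP$. In the second case each $r_i\prod_{j\ne i}u_{ij}/(u_{ij}+h)$ is a unit of $\PP$.

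Let $\Pi$ be the product of $\prod_{i<j}u^c_{ij}$ over all cusps $c$ of the second kind. The elements $r'_\beta=r_\beta\Pi/D^\beta\Pi$ are units of $\PP$ and satisfy \eqref{cocycle}. Letting $\tau^\beta$ act as $r'_\beta D^\beta$ makes $\PP\otimes_R\K$ an $A$-module, and $y\mapsto\Pi[y]$ is a state.

\medskip
{\bf Step 3. No cusp is of the second kind.} Suppose that $c$ is one. Attach a solid torus to $T_c$ with meridian $a_c$, and apply Lemma~\ref{glue}. The new state sends a skein $y$ in $Y$ to $\sum_w\sgn(w)\tau^{w\delta}(\Pi[y])$, taken modulo all $z^\beta-1$. Here $w$, $\delta$ and $\beta$ belong to the cusp $c$. We may therefore set $u^c=0$. Since $\Pi$ is antisymmetric, the $N!$ terms then become equal. Their sum is $[y]|_{u^c=h\delta}$ times a nonzero element which does not depend on $y$.

It follows that for a knot $L\subset Y$, the series $[L]|_{u^c=h\delta}$ depends only on the isotopy class of $L$ in the filled manifold. So does its constant term $\tr_\rho L$. Sliding over the meridian disc gives $\tr\rho(\gamma a_c)=\tr\rho(\gamma)$ for all $\gamma\in\pi_1Y$. As $\rho$ is irreducible, $\rho(a_c)=1$. This is a contradiction, so $\Pi=1$.

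\medskip
{\bf Step 4. The Gaussian.} For $\beta=(\beta_c)$ we can now write $r_\beta=\zeta(\sum b_c\otimes\beta_c)\exp l_\beta$, with $l_\beta$ in the maximal ideal of $\PP$. By \eqref{cocycle}, $(D^\beta-1)l_{\beta'}=(D^{\beta'}-1)l_\beta$. We have $D^\beta-1=h\partial_\beta U_\beta$, where $U_\beta=(e^{h\partial_\beta}-1)/h\partial_\beta$ is invertible. So as $\beta$ runs over a basis of $P$, the series $U_\beta^{-1}l_\beta$ are the components of a closed $1$-form. Let $\Psi\in\PP$ be its primitive which vanishes at $u=0$. Then $(D^\beta-1)\Psi=hl_\beta$ for every $\beta$. By \eqref{lead},
$$\Psi=\tfrac12\sum_c\theta_c(u^c,u^c)+O(u^3)+hO(u).$$
Substitute $u=h^{1/2}\xi$. Then $e^{\Psi/h}$ equals $\exp(\frac12\sum\theta_c(\xi^c,\xi^c))$ times an element of $1+h^{1/2}\C[\xi][[h^{1/2}]]$.

Let the generators $a_c\otimes\beta$ and $b_c\otimes\beta$ of $\WW$ act as $(\beta,\xi^c)$ and as the derivative in $\xi^c$ in the direction $\beta$. The Gaussian just written is killed by $(b_c-\theta_ca_c)\otimes\ft$, so its polynomial multiples form the module $\WW/\WW\hat\ell$. The required state is $\Phi(y)=[y]e^{\Psi/h}$.
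\end{proof}

\begin{remark}
The series $e^{\Psi/h}$ plays the part of the perturbative wave function of complex Chern--Simons theory \cite{DGLZ}.
\end{remark}

\section{States for Seifert pieces}

\subsection{Two building blocks}

Let $\LL$ be $\K[P]$ with all elements $1-q^rz^\alpha$ inverted, where $\alpha$ is a root and $r\in\Q$. Let $Y_0$ be the complement in $D^2\times S^1$ of $n\geq1$ open tubes parallel to the core. On each boundary torus, oriented as the boundary of its solid torus, use the fiber and the meridian to define $z^\beta$ and $\tau^\beta$.

Suppose that $Y=Y_0\cup Y'$, where $Y'$ is attached along the $n$ inner tori and has a state $\Phi'$ with values in $E'$. Let $\bar E$ be the largest quotient of $E'$ on which, for each $\beta$, the $n$ operators $z^\beta$ agree. Then $E=\LL\otimes_{\K[P]}\bar E$ is an $A_{\partial Y}$-module. The operator $\tau^\beta$ of the outer torus acts on $\LL$ and through all the inner tori at once.

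\begin{Lem}\label{planar}
There is a state on $Y$ with values in $E$ which sends $\emptyset$ to $\Delta^{1-n}\otimes\Phi'(\emptyset)$.
\end{Lem}

Let $Q$ be the orientable $I$-bundle over the Klein bottle. It has two Seifert fibrations. One has fiber $f$ and base a M\"obius band. The other has fiber $m$ and base a disc with two cone points of order $2$. The curves $f,m$ are a basis of $H_1(\partial Q)$. Let $\ft'$ and $\ft''$ be the $(-1)$- and $(+1)$-eigenspaces of $w_0$ on $\ft$, and note that $\delta\in\ft'$. Put $P'=P\cap\ft'$, $P''=P\cap\ft''$ and
$$\ell_Q=(f\otimes\ft'')\oplus(m\otimes\ft'),\qquad E_Q=A_{\partial Q}\Big/\sum_{g\in\Gamma_{\partial Q}\cap\ell_Q}A_{\partial Q}\,(e_g-\zeta(g)).$$

\begin{Lem}\label{klein}
There is a state on $Q$ with values in $E_Q$ which sends $\emptyset$ to $1$. Hence there is a Gaussian state of type $\ell_Q$ which sends $\emptyset$ to $1_{\ell_Q}$.
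\end{Lem}

Both lemmas are proved in section 8.

\subsection{Hyperbolic base orbifolds}

Let $Y$ be a Seifert manifold whose base has orbifold Euler characteristic $\chi<0$. Let $f$ be a regular fiber, framed by nearby fibers. Put
$$y_k=\sum_{j=0}^k\binom kj(-N^2)^{k-j}f^{(j)} .$$
If $f$ lies on a boundary torus, then $y_k=\Omega^k\emptyset$, where $\Omega=p_fp_{-f}-N^2$.

\begin{Prop}\label{seifert}
Suppose that $0\le2k<(N-1)|\chi|$.

{\rm(a)} If $\partial Y\neq\emptyset$, there is a Gaussian state with $\ell_T=f\otimes\ft$ on every boundary torus, such that $y_k\mapsto1_\ell$ and $y_j\mapsto0$ for $j>k$.

{\rm(b)} If $Y$ is closed, $y_0,\dots,y_k$ are linearly independent in $\Sk_N(Y)$.
\end{Prop}

\begin{proof}
(a) Choose one boundary torus as the outer one, and cut along vertical tori to write $Y=Y_0\cup Y'$. The components of $Y'$ are fibered solid tori of orders $d_l$, copies of $Q$ over M\"obius bands, and copies of $T\times I$. A copy of $T\times I$ is either a collar of another boundary torus, or is attached at both ends preserving the direction of the fiber. We have $\chi=1-n+\sum_l1/d_l$.

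Lemmas~\ref{norm}, \ref{planar} and \ref{klein} give a state $\Phi$ with values in $E=\LL\otimes\bar E$. Here $\bar E$ is a tensor product over $\K[P]$. It has a solid torus module for each $d_l$, a factor $E_Q$ for each $Q$, a factor $A_T$ for each collar, and a factor $A_T/[\K[P],A_T]=\K[P]$ for each remaining $T\times I$. Put $\fa=\ft$ if no $Q$ occurs, and $\fa=\ft'$ otherwise. No root vanishes on $\fa$, because $\delta\in\fa$. Each element of $\bar E$ is supported, as an element of a $\K[P]$-module, on finitely many cosets of the subtorus with Lie algebra $\fa$.

\medskip
{\bf Step 1. Polar parts.} Let $D$ denote a product of factors $1-q^rz^\alpha$. Call $D$ \emph{small} if its roots do not span $\fa^*$. The elements $D^{-1}\otimes e$ with $D$ small span an $A_{\partial Y}$-submodule of $E$. Let $E^{\rm pol}$ be the quotient.

In $E^{\rm pol}$, any element $D^{-1}\otimes e$ is killed by the annihilator of $e$, and by $D/D'$ for each small subproduct $D'$. At a common zero of these polynomials, the roots of the vanishing factors of $D$ span $\fa^*$. There are only finitely many such points in the support of $e$. So $\K[P]$ acts locally finitely on $E^{\rm pol}$. On a summand $\K[P]\tau^\beta$ of a collar factor, the fiber operators at the two ends are proportional. Hence the commutative algebra $Z$, generated by the operators $e_{f\otimes\beta}$ of all the boundary tori, also acts locally finitely.

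Let $E_\zeta\subset E^{\rm pol}$ be the generalized eigenspace of $Z$ with eigenvalues $\zeta(f\otimes\beta)$. The operators $\tau^\beta$ of the boundary tori permute the generalized eigenspaces freely. So $A_{\partial Y}\otimes_ZE_\zeta$ is a direct summand of $E^{\rm pol}$. Let $\Phi_\zeta$ be the state obtained by projecting to it.

We claim that $\Phi_\zeta(y_k)\in E_\zeta$. All the boundary tori give the same action of $\K[P]$ on $\Phi(y_k)$, and its denominator is a power of $\Delta$. So at a point of its support in $E^{\rm pol}$ we have $z^\alpha=1$ for a set of roots spanning $\fa^*$. If $Q$ occurs, we also have $z^\beta=1$ for $\beta\in P''$. The point given by $z^\beta=\zeta(f\otimes\beta)q^{(\beta,\nu)}$ satisfies these equations only if $\nu=0$. This proves the claim.

\medskip
{\bf Step 2. The element $\Phi_\zeta(y_k)$ is nonzero.} Let $\K[[\fa]]$ be the ring of power series in $u\in\fa$, with $z^\beta$ acting as $\zeta(f\otimes\beta)e^{(\beta,u)}$. We map each factor of $\bar E$ to this ring, linearly over $\K[P]$. For $E_Q$, $A_T$ and $\K[P]$, we project to the direct summand $\K[P]\cdot1$ and send $1$ to $1$.

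For a solid torus of order $d$, write $f=da+d'b$ in terms of a longitude and the meridian. Multiply the $\nu$th standard basis vector of its module by $s^{d'(\nu,\nu)/d}$, and call the result $c_\nu$. Then $e_{f\otimes\beta}c_\nu=c_{\nu+d\beta}$, and $\emptyset$ corresponds to a nonzero multiple of $\sum\sgn(w)c_{w\delta}$. Choose $\eta\in\C$ such that $\eta^2$ is a primitive $d$th root of unity and $\eta^d=\kappa(f)$. This is possible because $\kappa(f)=-1$ when $d$ is even. Send $c_\nu$ to $\eta^{2(\nu,\delta)}e^{(\nu,u)/d}$. By the Weyl denominator formula, $\emptyset$ goes to a unit times the product of those $u_{ij}$, $i<j$, for which $d$ divides $j-i$.

Multiplying these maps gives a $\K[P]$-linear map from $E$ to $\K[[\fa]][u_{ij}^{-1}]$. It sends $\Phi(y_k)$ to a unit times
\begin{equation}\label{image}
\Big(\sum_{i,j}(e^{u_{ij}}-1)\Big)^k\ \prod_{i<j}u_{ij}^{\,1-n+\#\{l\,:\,d_l\mid j-i\}} .
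\end{equation}

We choose coordinates $t_1,\dots,t_r$ on $\fa$ and intervals $I_0\subset\dots\subset I_r=\{1,\dots,N\}$ as follows.
\begin{align*}
\fa=\ft:&\quad r=N-1,&& t_p=u_p-u_{p+1},&& I_p=\{1,\dots,p+1\};\\
\fa=\ft':&\quad r=\lfloor N/2\rfloor,&& t_p=u_{r+1-p},&& I_p=\{r+1-p,\dots,N-r+p\}.
\end{align*}
In both cases the last variable occurring in $u_{ij}$ is $t_p$, where $I_p$ is the first interval containing $i$ and $j$. Expand in the field $\K((t_r))\cdots((t_1))$, that is, for $t_1\ll\dots\ll t_r$. The expansion of $1/u_{ij}$ has negative powers of its last variable only.

Now keep only the finitely many monomials in which all $r$ exponents are negative. This is a $\K[[\fa]]$-linear map to a module on which each $t_p$ is locally nilpotent. It kills $D^{-1}\otimes e$ for small $D$, since some $t_p$ is then the last variable of no root of $D$. So it suffices to find a monomial in \eqref{image} with all exponents negative.

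The leading monomial of \eqref{image} is $t_r^{2k}\prod_pt_p^{m_p}$. Adding an endpoint to an interval with $j$ elements creates one pair at each distance $1,\dots,j$. Therefore
$$m_p=\sum_{|I_{p-1}|\le j<|I_p|}\Big(j(1-n)+\sum_l\lfloor j/d_l\rfloor\Big)\le(|I_p|-1)\chi<0 .$$
Moreover $m_r+2k\le(N-1)\chi+2k<0$. This completes Step 2.

\medskip
{\bf Step 3. The Gaussian.} The subspace $\K\otimes(\WW/\WW\hat\ell)$ of $\VV_\ell$ is a polynomial ring, on which $\hat\ell$ acts by the constant vector fields. As a $Z$-module it is therefore the injective hull of $\K1_\ell$. So the $Z$-linear map $Z\,\Phi_\zeta(y_k)\to\K1_\ell$ with $\Phi_\zeta(y_k)\mapsto1_\ell$ extends to a map $E_\zeta\to\VV_\ell$. This induces a module map $A_{\partial Y}\otimes_ZE_\zeta\to\VV_\ell$. Compose it with $\Phi_\zeta$. Since $\Omega1_\ell=0$, the resulting state kills $y_j$ for $j>k$.

\medskip
(b) Remove a neighborhood of a regular fiber and construct $\Phi_\zeta$ as above. The module of the removed solid torus is free of rank one over $Z$, with $\emptyset\mapsto\Delta$. So Lemma~\ref{glue} gives a map $\Sk_N(Y)\to E_\zeta$ with $y_j\mapsto\Omega^j\Delta\Phi_\zeta(\emptyset)$. In Step 2, the factor $\Delta$ has the effect of one more solid torus with $d_l=1$. So the same estimate holds with the Euler characteristic of the closed base, and the image of $y_k$ is nonzero. Since $\Omega$ is locally nilpotent on $E_\zeta$, the images of $y_0,\dots,y_k$ are independent.
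\end{proof}

\begin{remark}
Iterated residues of this kind are familiar from Verlinde sums, see Szenes \cite{Sz}. Gilmer and Masbaum \cite{GM} used such sums to bound the Kauffman bracket skein module of a surface times a circle from below.
\end{remark}

\section{The general case}

By geometrization \cite[chapter 1]{AFW}, a closed oriented irreducible $3$-manifold $M$ is of one of the following types.

\begin{enumerate}
\item[(A)] $M$ is hyperbolic.
\item[(B)] $M$ is Seifert fibered with $\chi<0$.
\item[(C)] $M$ is a torus bundle.
\item[(D)] $M$ is a rational homology sphere with spherical, Euclidean, Nil or Sol geometry.
\item[(E)] $M$ is not geometric. Each JSJ piece is then cusped hyperbolic, Seifert fibered with $\chi<0$, or a copy of $Q$. No two copies of $Q$ are adjacent.
\end{enumerate}

Here we have used that a Euclidean, Nil or Sol manifold with $b_1>0$ is a torus bundle.

\begin{Prop}\label{jsj}
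Let $M$ be of type {\rm(E)}, and let $Y$ be one of its pieces.

{\rm(a)} If $Y$ is hyperbolic, there is a linear map $\phi:\Sk_N(M)\to\K$ with $\phi(L)=\tr_\rho L+O(h^{1/2})$ for all links $L\subset Y$.

{\rm(b)} If $Y$ is Seifert fibered with $\chi<0$, and $2k<(N-1)|\chi|$, then $y_0,\dots,y_k$ are linearly independent in $\Sk_N(M)$.
\end{Prop}

\begin{proof}
Each piece has a Gaussian state with $\emptyset\mapsto1_\ell+O(h^{1/2})$, by Proposition~\ref{hyp}, Lemma~\ref{klein}, or Proposition~\ref{seifert} with $k=0$. We check transversality at a JSJ torus $T$.

For a piece other than $Q$, the Lagrangian is the tensor product of $\ft$ with a line in $H_1(T;\C)$. Distinct lines give transverse Lagrangians. A line other than those of $f$ and $m$ gives a Lagrangian transverse to $\ell_Q$. The line of a cusp is not real, so it differs from every fiber. Two cusps induce opposite orientations on $T$, so their lines lie in opposite hemispheres of $\mathbb P(H_1(T;\C))$. If both sides are Seifert fibered, then no fibration on one side matches one on the other, by the minimality of the JSJ decomposition.

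So Lemma~\ref{pair} applies, and gives (a). For (b), let $i\le k$, and use on $Y$ the state of Proposition~\ref{seifert} for $i$. We obtain $\phi_i$ with $\phi_i(y_i)\ne0$ and $\phi_i(y_j)=0$ for $j>i$.
\end{proof}

For torus bundles we use twisted traces on the quantum torus, as in \cite{Ki,GJV2,BJVV}. Let $\psi$ be the monodromy on $H_1(T)$. Choose $w\in W$, and put $\Xi=\psi\otimes w$. Choose a $\Xi$-invariant character $\eta:\Gamma_T\to\C^*$.

\begin{Prop}\label{bundle}
There is a linear map $\phi:\Sk_N(M)\to\K$ which is given on skeins in $T\times I$ by the following rule. If $g=(\Xi-1)g'$ with $g'\in\Gamma_T\otimes\Q$, then $\phi(e_g)=\eta(g)s^{\omega(g',\Xi g')}$. Otherwise $\phi(e_g)=0$.
\end{Prop}

\begin{proof}
Since $\Xi$ preserves $\omega$, the exponent does not depend on the choice of $g'$. If $g_1+g_2=(\Xi-1)g'$, then $g_2+\Xi g_1=(\Xi-1)(g'+g_1)$, and
$$\omega(g_1,g_2)+\omega(g',\Xi g')=\omega(g_2,\Xi g_1)+\omega(g'+g_1,\Xi g'+\Xi g_1).$$
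Hence $\phi(e_{g_1}e_{g_2})=\phi(e_{g_2}e_{\Xi g_1})$ for all $g_1,g_2$. The inclusion $A_T^W\to A_T$ remains a state on $T\times I$ when the action at one end is twisted by $w$. Apply Lemma~\ref{glue} to this state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
If $\emptyset$ vanishes in $\Sk_N(M)$, it vanishes in a compact submanifold, and hence in the double of that submanifold. So we may assume that $M$ is closed. By the facts recalled in section 2.1, we may also assume that it is connected and irreducible. For type (A), use Theorem~\ref{MP} and Proposition~\ref{rigid}. For type (B), use Proposition~\ref{seifert}(b) with $k=0$. For type (C), Proposition~\ref{bundle} gives $\phi(\emptyset)=1$. For type (D), apply Proposition~\ref{rigid} to the trivial representation. For type (E), use Proposition~\ref{jsj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that $F\emptyset=0$ in $S_\Lambda(M)$, for a nonzero Laurent polynomial $F(x,v,s)$. For large $N$, the substitution \eqref{spec} sends the monomials of $F$ to distinct powers of $s$. Then $F\ne0$ in $\K$, which contradicts Theorem~\ref{T3}.
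\end{proof}

\section{An example in a union of two knot exteriors}

Let $M=Y_1\cup_TY_2$ be a union of two trefoil exteriors, glued so that their fibers $f_1,f_2$ have different slopes. Orient $T$ as $\partial Y_1$. Use the states of Proposition~\ref{seifert} with $k=0$, so that $\phi(\emptyset)=1$. A simple closed curve on $T$ has the form $a=c_1f_1+c_2f_2$ with $c_1,c_2\in\Q$. Normal ordering gives
$$\phi(a)=\kappa(a)^{N-1}\,N\,s^{\,c_1c_2(f_1\cdot f_2)(1-1/N)} .$$
In particular each fiber has the value $\pm N$, while an unknot has the value $(s^N-s^{-N})/(s-s^{-1})$.

Now take two hyperbolic knot exteriors instead. To leading order, $\phi$ restricts on each $Y_i$ to the character of its geometric representation. These two representations do not come from a representation of $\pi_1M$, because their cusp shapes differ. That difference is the transversality needed in Lemma~\ref{pair}.

\section{Proof of Lemma~\ref{deform}}

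We compare two handlebodies inside the representation variety of a surface. Gunningham, Jordan and Safronov \cite{GJS} took this point of view to prove finiteness. Localization of skein modules at a character appears, for roots of unity, in \cite{FFK}. All cohomology below has coefficients in $\Ad\rho$.

Fill each $T_c$ along $a_c$. Put the cores of the fillings in bridge position with respect to a Heegaard surface. Tube along bridges until each core meets the surface twice. Remove the fillings again, and also remove a small ball centered on the surface. The resulting manifold $Y^\circ$ has the same skein module as $Y$, and it splits as $H_1\cup_\Sigma H_2$.

Each $H_i$ is a handlebody obtained from $\Sigma\times I$ by attaching $2$-handles, on the top for $H_1$ and on the bottom for $H_2$. The boundary of $\Sigma$ consists of a curve $\mu$ and pairs of parallel curves $a_c,a'_c\subset T_c$. In each $\partial H_i$, the curve $\mu$ bounds a disc and each pair bounds an annulus.

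Let $B=\Sk^R(\Sigma\times I)$, and let $J_i$ be the kernel of the surjection $B\to\Sk^R(H_i)$. These are one-sided ideals, spanned by handle slides, and
$$\Sk^R(Y)=B/(J_1+J_2).$$
Put $X=\Hom(\pi_1\Sigma,G)$ and $X_i=\Hom(\pi_1H_i,G)$. These varieties are smooth, and $X_1\cap X_2=\Hom(\pi_1Y,G)$ as schemes. The ideal $I_i\subset\C[X]$ of $X_i$ is generated by the matrix entries of $c-1$, for the attaching curves $c$ of $H_i$.

The skein module of a handlebody is free over $R$, with a basis of colorings of a spine. By the Peter--Weyl theorem, its reduction modulo $h$ is the ring of invariant functions. So $B$ and $B/J_i$ have no $h$-torsion, $B/hB=\C[X]^G$, and $J_i$ has image $I_i^G$ in $\C[X]^G$.

Let $I_0\subset I_1\cap I_2$ be the ideal generated by the entries of $\mu-1$ and by the differences $\sigma-\sigma'$, where $\sigma'$ is formed with $a'_c$ in place of $a_c$.

\begin{Lem}\label{clean}
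Near $\rho$, the scheme $X_1\cap X_2$ is smooth and $I_1\cap I_2=I_1I_2+I_0$.
\end{Lem}

\begin{proof}
Tangent spaces at $\rho$ are spaces of $1$-cocycles. By the Mayer--Vietoris sequence, $T_\rho X/(T_\rho X_1+T_\rho X_2)=H^2(Y^\circ)$. By Poincar\'e duality, the hypothesis on $H^1$ says that $H^2(Y^\circ)\to H^2(\partial Y^\circ)$ is injective.

Consider a cocycle which is killed by the differentials of $I_0$. It vanishes on $\mu$. Since $\rho(a_c)$ is regular, the $d\sigma$ are coordinates on $H^1(a_c)$ \cite{St}. So the classes of the cocycle on $a_c$ and $a_c'$ agree. Its restriction to $\partial\Sigma$ therefore extends over $H_1\cap\partial Y^\circ$, and its image in $H^2(\partial Y^\circ)$ is zero. Thus the cocycle lies in $T_\rho X_1+T_\rho X_2$.

So we can choose a sequence $\mathbf e_0$ in $I_0$ whose differentials are a basis for the intersection of the two conormal spaces. Extend it by a sequence $\mathbf e_i$ in $I_i$ to a basis for the conormal space of $X_i$. Then $\mathbf e_0,\mathbf e_1,\mathbf e_2$ are part of a coordinate system at $\rho$, and locally $I_i=(\mathbf e_0,\mathbf e_i)$. Both claims follow.
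\end{proof}

The support of $(I_1\cap I_2)/(I_1I_2+I_0)$ is closed and $G$-invariant, and it misses the closed orbit of $\rho$. So this module is killed by an invariant function which is nonzero at $\rho$. Hence $(I_1\cap I_2)^G$ and $(I_1I_2+I_0)^G$ agree near the character of $\rho$.

\begin{Lem}\label{lift}
Every element of $(I_1I_2+I_0)^G$ is the reduction of an element of $J_1\cap J_2$.
\end{Lem}

\begin{proof}
Taking invariants is exact. So $(I_1I_2)^G$ is spanned by functions $\tr\big(F\cdot((c_1-1)\otimes(c_2-1))\big)$. Here $c_i$ is an attaching curve of $H_i$, and $F:X\to\End(V\otimes V)$ is equivariant. By the Peter--Weyl theorem, we may assume that $F$ is given by a colored graph with four ends. Closing these ends gives a graph $L\subset\Sigma\times I$ with two marked edges.

Let $L_1$ be obtained by banding the first edge to $c_1$ near the top. Let $L_2$ be obtained by banding the second edge to $c_2$ near the bottom. Let $L_{12}$ have both bands. Then $L_{12}-L_1-L_2+L$ reduces to the given function, and it vanishes in both handlebodies.

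In the same way, $\tr(F\cdot(\mu-1))$ is the reduction of the difference between a graph banded to $\mu$ and the graph itself. This vanishes in both handlebodies. So does every multiple of $\sigma-\sigma'$.
\end{proof}

Let $\fM\subset B$ be the kernel of reduction modulo $h$ followed by evaluation at $\rho$. Filter $\Sk^R(Y)$ by the images $\mathcal G^l$ of the powers $\fM^l$. Let $\hat B$ be the $\fM$-adic completion of $B$, and let $\hat J_i$ be the closure of $J_i$. Since $\hat B$ is an inverse limit of finite dimensional spaces, sums and continuous images of closed subspaces are closed. In particular $\hat S=\hat B/(\hat J_1+\hat J_2)$.

Each ring $B/h^kB$ is Noetherian. The ideal $\fM$ is generated by a centralizing sequence, namely $h$ followed by lifts of generators of $\fM/hB$. So it has the Artin--Rees property \cite[4.2.2, 4.2.7]{MR}, and completion is exact on finitely generated $B/h^kB$-modules. Let $E$ be $B$, $B/J_1$ or $B/J_2$. Complete the sequences
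$$0\to E/h^kE\xrightarrow{\ h\ }E/h^{k+1}E\to E/hE\to0$$
and take the limit over $k$. We find that $\hat B$ and $\hat B/\hat J_i$ have no $h$-torsion, and that their reductions are the completions of $\C[X]^G$ and $\C[X_i]^G$. This proves (c).

For (b), suppose that $hy=j_1+j_2$, with $y\in\hat B$ and $j_i\in\hat J_i$. The reduction of $j_1$ lies in the completions of both $I_1^G$ and $I_2^G$, and so in the completion of $(I_1\cap I_2)^G$. By Lemmas~\ref{clean} and \ref{lift}, the image of $\hat J_1\cap\hat J_2$ is dense in that ideal. It is also closed. So there is $j\in\hat J_1\cap\hat J_2$ with $j\equiv j_1$ modulo $h$. Since $\hat B/\hat J_i$ has no torsion, $j_1-j\in h\hat J_1$ and $j_2+j\in h\hat J_2$. Since $\hat B$ has no torsion, $y\in\hat J_1+\hat J_2$. This proves (b).

The second half of (a) holds because $h$ and $\sigma-\sigma(\rho)$ lie in $\fM$. For the first half, put elements $m_1,\dots,m_l$ of $\fM$ in successive layers of $\Sigma\times I$. Let $L$ be any colored graph in $Y$ disjoint from them. We show by induction on $l$ that $L\cup m_1\cup\dots\cup m_l\in\mathcal G^l$. Move $L$ into a further layer, which gives an element of $\mathcal G^l$. On the way $L$ crosses the $m_i$ finitely many times. The square of the braiding is the identity modulo $h$. So crossing $m_i$ changes the skein by a term $hL'\cup\bigcup_{j\ne i}m_j$. By induction this lies in $h\mathcal G^{l-1}\subset\mathcal G^l$. \qed

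\section{Proofs of Lemmas~\ref{planar} and \ref{klein}}

Let $U$ be $U_s(\mathfrak{sl}_N)$, with Cartan elements $K_\beta$, $\beta\in P$, which act on vectors of weight $\nu$ by $s^{(\beta,\nu)}$. If $X$ is a fixed module, the braiding of an arbitrary module with $X$ is the flip composed with a fixed element of $U\otimes\End(X)$. The same holds for the inverse braiding.

\begin{proof}[Proof of Lemma~\ref{planar}]
We use radial parts, as in Etingof and Kirillov \cite{EK}. We claim that for each $\xi\in U$ there is a finite sum $\sum C_\beta\tau^\beta$, with $\beta\in\frac12P$ and $C_\beta\in\LL$, which takes $\tr_X(z)$ to $\tr_X(\xi z)$ for every module $X$.

The De Concini--Kac filtration of $U$ is indexed by a well ordered set. In its associated graded algebra, the root vectors and the $K_\beta$ commute up to powers of $s$ \cite[section 1]{DK}. We may assume that $\xi$ is a PBW monomial, and use induction on its degree. If $\xi=K_\beta$, take $\tau^{\beta/2}$. Otherwise $\xi=\xi_\alpha\xi'$, for a root vector $\xi_\alpha$ of weight $\alpha$. Then
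$$\tr_X(\xi z)=z^\alpha\tr_X(\xi'\xi_\alpha z)=s^jz^\alpha\tr_X(\xi z)+z^\alpha\tr_X(\xi''z),$$
where $j\in\Z$ and $\xi''$ has lower degree. Dividing by $1-s^jz^\alpha$ proves the claim.

By filling the tubes with skeins, we may regard $y\in\Sk_N(Y_0)$ as an $n$-linear operator on $\Delta\K[P]^W$. Color the tubes by modules $X_1,\dots,X_n$, and cut along a meridian disc which meets $y$ in an object $X$. The resulting endomorphism is given by an element of $U^{\otimes n}\otimes\End(X)$ which does not depend on the $X_j$. By the claim, the operator of $y$ has the form
$$(F_1,\dots,F_n)\mapsto\sum_\beta C_\beta\prod_j\tau^{\beta_j}F_j,\qquad\beta\in(\tfrac12P)^n,\quad C_\beta\in\LL .$$
The coefficients are unique, by the linear independence of distinct ring homomorphisms. The empty skein gives $\Delta^{1-n}\prod F_j$.

Discard the terms with $\beta\notin P^n$. By Lemma~\ref{norm}, what remains is a state on $Y_0$, where the quantum tori act by composition of operators. Glue it to $\Phi'$ by Lemma~\ref{glue}, and map $C\tau^\beta\otimes e$ to $C\otimes\tau_1^{\beta_1}\cdots\tau_n^{\beta_n}e\in E$.
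\end{proof}

\begin{proof}[Proof of Lemma~\ref{klein}]
View $S^2\times S^1$ as the mapping torus of a rotation through $\pi$. Then $Q$ is the exterior of a regular orbit, which is a closed $2$-braid with one crossing. We take this crossing to be negative. The curve $f$ is a meridian of the orbit, and $m$ is a nearby orbit. The framing given by $m$ is the blackboard framing with one negative twist added.

For $y\in\Sk_N(Q)$, let $J_y(\lambda+\delta)\in\K$ be the value in $S^2\times S^1$ of $y$ together with this framed orbit colored by $V_\lambda$. Extend $J_y$ to an antisymmetric function on $P$. Then $y\mapsto J_y$ is a state with values in the dual of the solid torus module. Here $e_{m\otimes\beta}$ translates a function by $\beta$, and $e_{f\otimes\beta}$ multiplies it by $q^{(\beta,\,\cdot\,)}$. We work modulo the submodule of functions which vanish on some translate of the dominant chamber. So we may take $\lambda$ to be far from the walls.

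Cut along a sphere which meets $y$ in an object $X$. Then $J_y(\lambda+\delta)$ is a trace on $\Hom_U(V_\lambda\otimes V_\lambda,X^*)$. Let $v_\pm$ be highest and lowest weight vectors of $V_\lambda$, and put $v_0=v_+\otimes v_-$. Evaluation at $v_0$ identifies this space with the weight space $X^*[\lambda+w_0\lambda]$ \cite[23.3]{Lu}. In particular $J_y$ is supported on finitely many cosets of $P'$.

The operator whose trace we need is a product of two factors. The first comes from a fixed element of $U\otimes U\otimes\End(X)$. Let $\mathcal E$ be the span of the functions $\lambda\mapsto s^{(\beta,\lambda)}$, $\beta\in P$. Any fixed element of $U\otimes U$ takes $v_0$ to an $\mathcal E$-linear combination of vectors $\xi^-v_+\otimes\xi^+v_-$, with fixed monomials $\xi^\pm\in U^\pm$. Up to a unit of $\mathcal E$, such a vector equals $\xi^-\xi^+v_0$ plus an $\mathcal E$-linear combination of similar vectors with shorter monomials. By induction it is an $\mathcal E$-linear combination of vectors $\xi v_0$, with fixed $\xi\in U$. So on each coset the first factor has matrix entries in $\mathcal E$.

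The second factor is the inverse braiding of $V_\lambda\otimes V_\lambda$, times the inverse twist $s^{-(\lambda,\lambda+2\delta)}$. We use the half twist $\mathsf t$ of \cite{ST}. This is a natural invertible operator on $U$-modules which takes weight $\nu$ to weight $w_0\nu$. The inverse braiding on $V_\lambda\otimes V_\lambda$ is $\mathsf t^{-1}\circ(\mathsf t\otimes\mathsf t)\circ\mathrm{flip}$, and $\mathsf t^2$ acts on $V_\lambda$ by $(-1)^{2(\lambda,\delta)}s^{(\lambda,\lambda+2\delta)}$. So the second factor takes $v_0$ to $(-1)^{2(\lambda,\delta)}\mathsf t^{-1}v_0$. By naturality it acts on $X^*[\lambda+w_0\lambda]$ as $(-1)^{2(\lambda,\delta)}\mathsf t^{-1}$.

Thus $J_y$ is a linear combination of functions which equal $(-1)^{2(\lambda,\delta)}s^{(\beta,\lambda)}$ on one coset of $P'$ and vanish elsewhere. The function $J_\emptyset$ is the one with $\beta=0$ and coset $P'$. Since $\delta\in P'$, nonproportional functions of this kind remain independent in our quotient. The $e_g$ permute them up to scalars. So those in the orbit of $J_\emptyset$ span a direct summand of their span, and we project to it.

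The function $J_\emptyset$ is an eigenvector of $e_g$ exactly when $g\in\ell_Q$. The eigenvalue is $1$ for $g=f\otimes\beta$ with $\beta\in P''$, and $(-1)^{2(\beta,\delta)}$ for $g=m\otimes\beta$ with $\beta\in P'$. Both equal $\zeta(g)$, because $P''\perp\delta$ and $\kappa(m)=-1$. So the summand is $E_Q$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

By the connected sum theorem \cite{GZ2}, Theorem~\ref{T1} and the Poincar\'e conjecture, we may assume that $M$ is irreducible and $\pi_1M\ne1$. For each type in section 5 we choose $\gamma$, and exclude a relation
\begin{equation}\label{rel}
\sum_{k=0}^nF_k(x,v,s)\,\gamma^{(k)}=0
\end{equation}
in $S_\Lambda(M)$, with Laurent polynomials $F_k$ not all zero.

\medskip
{\bf Manifolds with a hyperbolic piece.} We include type (A) here. Let $\gamma$ be a knot in that piece whose holonomy has an eigenvalue $\lambda$ with $|\lambda|>1$. Under \eqref{spec}, each nonzero $F_k$ becomes a nonzero element of $\Q[N^{\pm1}][[h]]$. Take the lowest power of $h$ which occurs in any of these series, and let $c_k(N)$ be its coefficient in $F_k$. Apply the map $\phi$ of Proposition~\ref{rigid} or \ref{jsj}(a) to \eqref{rel}. The leading term gives
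$$\sum_kc_k(N)\Big(\frac{\lambda^N-\lambda^{-N}}{\lambda-\lambda^{-1}}\Big)^{2k}=0\qquad\text{for all }N\ge2 .$$
This is impossible, since the last nonzero term dominates as $N\to\infty$.

\medskip
In the remaining cases we show that $\gamma^{(0)},\dots,\gamma^{(n)}$ are independent in $\Sk_N(M)$ for all large $N$. This excludes \eqref{rel}, as in the proof of Theorem~\ref{T1}.

\medskip
{\bf Manifolds with a Seifert piece having $\chi<0$.} We include type (B) here. Let $\gamma$ be a regular fiber, and use Proposition~\ref{seifert}(b) or \ref{jsj}(b).

\medskip
For types (C) and (D), we construct linear maps $\phi_j:\Sk_N(M)\to\K$, indexed by a set of integers $j$ whose size tends to infinity with $N$. For fixed $N$, the value $\phi_j(\gamma^{(k)})$ will be a polynomial in $j$ of degree exactly $2k$, up to $O(h)$. Independence follows once there are more than $2n$ indices.

\medskip
{\bf Type (C).} We use Proposition~\ref{bundle}, with $\gamma$ a simple closed curve in the fiber. Suppose first that $\tr\psi\ne2$. Since $\det(\psi\mp1)=2\mp\tr\psi$, there is $d\in\{1,2\}$ with $|\det(\psi^d-1)|\ge2$. Choose a nontrivial $\psi^d$-invariant character $\eta_0$ of $H_1(T)$, and choose $\gamma$ with $\eta_0(\gamma)\ne1$.

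Let $j\le N/d$ be a multiple of the order of $\eta_0$, and let $w$ be a product of $j$ disjoint $d$-cycles. As $i$ runs through one of these cycles, let $\eta(\,\cdot\otimes\varepsilon_i)$ run through the characters $\eta_0\psi^l$, $0\le l<d$. For the other indices $i$, let it be trivial. The product of these $N$ characters is trivial, so $\eta$ is defined on $\Gamma_T$. The map $\Xi-1$ is invertible over $\Q$, and so
$$\phi_j(\gamma^{(k)})=|N-jc|^{2k}+O(h),\qquad c=\sum_{0\le l<d}\big(1-\eta_0(\psi^l\gamma)\big)\ne0 .$$

If $\tr\psi=2$, choose $\gamma\notin(\psi-1)H_1(T;\Q)$. Let $\eta=1$, and let $w$ have two cycles, of lengths $j$ and $N-j$. As $\psi$ is unipotent, $\gamma\otimes\beta$ lies in the rational image of $\Xi-1$ exactly when $\beta$ is orthogonal to the line fixed by $w$. So, up to $O(h)$, the value $\phi_j(\gamma^{(k)})$ is the constant term in $t$ of $(jt+N-j)^k(jt^{-1}+N-j)^k$. This is $\sum_i\binom ki^2j^{2i}(N-j)^{2k-2i}$, which has degree $2k$ in $j$.

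\medskip
{\bf Type (D).} We first find a nontrivial unitary representation $\rho_0$ of $\pi_1M$, with finite image, such that $H^1(M;\rho_0)$, $H^1(M;\rho_0^*)$ and $H^1(M;\End\rho_0)$ vanish. If $\pi_1M$ is finite, any nontrivial representation will do.

Otherwise $M$ is either Seifert fibered over $S^2(2,3,6)$, $S^2(2,4,4)$ or $S^2(3,3,3)$, or is a union of two copies of $Q$ along a torus $T$. In the first case $H_1(M)$ maps onto a group of order $6$, $8$ or $9$. In the second, the image of $H_1(T)$ is $H_1(T)/\langle2f_1,2f_2\rangle$ and has index $4$, where $f_1,f_2$ are the fibers over the two M\"obius bands. So $H_1(M)$ has at least five nontrivial characters. The maximal abelian cover of $M$ has first Betti number at most $3$. Hence one of these characters has vanishing $H^1$, and so does its complex conjugate. Take it as $\rho_0$.

Let $d=\dim\rho_0$, and choose $\gamma$ with $\rho_0(\gamma)\ne1$. Let $j\le N/d$ be a multiple of the order of $\det\rho_0$. Proposition~\ref{rigid} applies to the sum of $j$ copies of $\rho_0$ and $N-jd$ trivial representations. It gives
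$$\phi_j(\gamma^{(k)})=|N-jc|^{2k}+O(h),\qquad c=d-\tr\rho_0(\gamma)\ne0 .$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, {\em $3$-manifold groups}, European Math. Soc. (2015).

\bibitem{Ba} J.~W.~Barrett, {\em Skein spaces and spin structures}, Math. Proc. Cambridge Philos. Soc. 126 (1999), 267--275.

\bibitem{BJVV} J.~Bierent, D.~Jordan, M.~Vancraeynest and M.~Vazirani, {\em The skein partition function of the mapping torus}, arXiv:2511.19139.

\bibitem{Co} C.~Cornwell, {\em A polynomial invariant for links in lens spaces}, J. Knot Theory Ramifications 21 (2012).

\bibitem{DK} C.~De Concini and V.~Kac, {\em Representations of quantum groups at roots of $1$}, Progr. Math. 92, Birkh\"auser (1990), 471--506.

\bibitem{DKS} R.~Detcherry, E.~Kalfagianni and A.~S.~Sikora, {\em Kauffman bracket skein modules of small $3$-manifolds}, arXiv:2305.16188.

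\bibitem{DGLZ} T.~Dimofte, S.~Gukov, J.~Lenells and D.~Zagier, {\em Exact results for perturbative Chern--Simons theory with complex gauge group}, Commun. Number Theory Phys. 3 (2009), 363--443.

\bibitem{EK} P.~Etingof and A.~Kirillov, Jr., {\em Macdonald's polynomials and representations of quantum groups}, Math. Res. Lett. 1 (1994), 279--296.

\bibitem{FFK} M.~Farajzadeh-Tehrani, C.~Frohman and J.~Kania-Bartoszynska, {\em The Kauffman bracket skein module at an irreducible representation}, arXiv:2402.17037.

\bibitem{GM} P.~M.~Gilmer and G.~Masbaum, {\em On the skein module of the product of a surface and a circle}, Proc. Amer. Math. Soc. 147 (2019), 4091--4106.

\bibitem{GZ1} P.~M.~Gilmer and J.~K.~Zhong, {\em On the Homflypt skein module of $S^1\times S^2$}, Math. Z. 237 (2001), 769--814.

\bibitem{GZ2} P.~M.~Gilmer and J.~K.~Zhong, {\em The Homflypt skein module of a connected sum of $3$-manifolds}, Algebr. Geom. Topol. 1 (2001), 605--625.

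\bibitem{GJS} S.~Gunningham, D.~Jordan and P.~Safronov, {\em The finiteness conjecture for skein modules}, Invent. Math. 232 (2023), 301--363.

\bibitem{GJV1} S.~Gunningham, D.~Jordan and M.~Vazirani, {\em Quantum character theory}, arXiv:2309.03117.

\bibitem{GJV2} S.~Gunningham, D.~Jordan and M.~Vazirani, {\em Skeins on tori}, arXiv:2409.05613.

\bibitem{Ka} U.~Kaiser, {\em HOMFLYPT skein theory, string topology and $2$-categories}, arXiv:2005.00494.

\bibitem{KL} E.~Kalfagianni and X.-S.~Lin, {\em The HOMFLY polynomial for links in rational homology $3$-spheres}, Topology 38 (1999), 95--115.

\bibitem{Ki} P.~Kinnear, {\em Skein module dimensions of mapping tori of the $2$-torus}, arXiv:2304.07332.

\bibitem{Lu} G.~Lusztig, {\em Introduction to quantum groups}, Birkh\"auser (1993).

\bibitem{MR} J.~C.~McConnell and J.~C.~Robson, {\em Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc. (2001).

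\bibitem{MP1} P.~Menal-Ferrer and J.~Porti, {\em Twisted cohomology for hyperbolic three manifolds}, Osaka J. Math. 49 (2012), 741--769.

\bibitem{MP2} P.~Menal-Ferrer and J.~Porti, {\em Local coordinates for $SL(n,\C)$-character varieties of finite-volume hyperbolic $3$-manifolds}, Ann. Math. Blaise Pascal 19 (2012), 107--122.

\bibitem{Mo} S.~Montgomery, {\em Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer (1980).

\bibitem{MS} H.~Morton and P.~Samuelson, {\em The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra}, Duke Math. J. 166 (2017), 801--854.

\bibitem{Si} A.~S.~Sikora, {\em Skein theory for $SU(n)$-quantum invariants}, Algebr. Geom. Topol. 5 (2005), 865--897.

\bibitem{ST} N.~Snyder and P.~Tingley, {\em The half-twist for $U_q(\mathfrak g)$ representations}, Algebra Number Theory 3 (2009), 809--834.

\bibitem{St} R.~Steinberg, {\em Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965), 49--80.

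\bibitem{Sz} A.~Szenes, {\em Iterated residues and multiple Bernoulli polynomials}, Internat. Math. Res. Notices (1998), 937--956.

\end{thebibliography}

\end{document}
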